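# The CM points of the Hecke triangle curves, and a converse to Sun's determinant identities

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine every fibre with complex multiplication (CM) in the families of abelian varieties attached to the non-arithmetic Hecke triangle groups. Apart from the elliptic points there is exactly one CM point, and it lies on the curve of signature $(2,5,\infty)$. This solves the André–Oort problem explicitly for all these curves. It also shows that the elliptic-curve mechanism behind Sun's Jacobi-symbol determinants has exactly one nontrivial analogue in higher dimension.

## 1. Results

Li and Yan [LY] proved Sun's conjectures on determinants with entries $\left(\frac{j^2+cjk+dk^2}{p}\right)$. They relate the eigenvalues attached to characters of order $N=2,3,4,6$ to CM elliptic curves, and they propose a systematic search for further identities of this kind. For other $N$ the eigenvalues come from higher-dimensional abelian varieties, and one needs to know when these have CM.

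For $N\ge3$ and $t\in\mathbb C\setminus\{\pm1\}$ let
$$C_t:\quad y^2=x^{2N}-2tx^N+1 .$$
Let $A_t\subset \operatorname{Jac}C_t$ be the part on which $x\mapsto\zeta_Nx$ acts through primitive $N$-th roots of unity. It has dimension $\phi(N)$. We say that an abelian variety has CM if all its simple factors do. For $N=3,4,6$, $A_t$ is isogenous to the square of an elliptic curve, and it has CM for infinitely many $t$.

**Theorem 1.** *Let $N\ge5$, $N\ne6$. Then $A_t$ has CM if and only if $t=0$, or $N=10$ and $t^2=242/243$.*

The Hecke group of index $q$ is generated by $\tau\mapsto-1/\tau$ and $\tau\mapsto\tau+2\cos(\pi/q)$. Let $J_q$ be its Hauptmodul, with values $0,1,\infty$ at the elliptic point of order $q$, at $i$, and at the cusp.

**Theorem 2.** *Let $q\ge5$, $q\neq6$.*

*(a) Both $\tau$ and $J_q(\tau)$ are algebraic if and only if $\tau$ is an elliptic point, or $q=5$ and $J_5(\tau)=243$.*

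*(b) Let $T_q$ be the Chebyshev polynomial and $t\ne\pm1$. The Jacobian of $y^2=T_q(x)-t$ has CM if and only if $t=0$, or $q=5$ and $t^2=242/243$.*

*(c) The value ${}_2F_1(\frac14-\frac1{2q},\frac14+\frac1{2q};\frac12;z)$ is transcendental for every algebraic $z$ with $0<|z|<1$.*

Write $(c,d)_p$ and $\{c,d\}_p$ for Sun's determinants, with indices $1\le j,k\le p-1$ and $2\le j,k\le p-2$ respectively. The first matrix has eigenvectors $\bar\chi$, where $\chi$ runs over the characters of $\mathbb F_p^\times$, and eigenvalues
$$\lambda_\chi=\sum_{x\in\mathbb F_p^\times}\chi(x)\left(\frac{x^2+cx+d}{p}\right).$$

**Theorem 3.** *Let $c,d\in\mathbb Z$ with $cd(c^2-4d)\ne0$, and let $N\ge5$, $N\ne6$. The primes $p\equiv1\pmod N$ such that $\lambda_\chi=0$ for $\chi$ of order $N$ have density zero, unless $N=10$ and $243c^2=968d$. In that case they include all $p\equiv11,21\pmod{40}$ with $p\nmid d$. In particular,*
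$$(44,486)_p=\{44,486\}_p=0\qquad\text{for all primes }p\equiv11,21\pmod{40}.$$

Theorem 3 concerns exact vanishing for each fixed $N$. It does not treat divisibility by $p$, or orders $N$ growing with $p$.

**Previous results.** For each $N$ in Theorem 1, the André–Oort conjecture for $\mathcal A_g$, proved by Tsimerman [Ts], shows that there are finitely many CM fibres. That proof is ineffective. Binyamini and Masser [BM] gave an effective procedure for non-compact curves in Hilbert modular varieties of dimension two or of odd dimension. It treats one curve at a time, and they do not list the points. Finiteness of the set of exceptions in Theorem 2(c) follows from work of Wolfart, Cohen–Wüstholz and Edixhoven–Yafaev; see [EY].

The curves in Theorem 2(b) were studied in [TTV], and partial Hasse invariants of triangle curves in [BL]. The fibre $t=0$ is a quotient of a Fermat curve. The exceptional fibre comes from one of van Wamelen's CM curves [vW].

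What is new is that there are no other CM fibres, for any $N$ and over any number field. I know of no earlier complete determination even for a single non-arithmetic Hecke group.

**Method.** We work at one small prime $p$ and compare the differential equations satisfied by the different eigenspaces of cohomology. The obstruction modulo $p^2$ in §4.3 follows an idea of Dwork and Ogus [DO], later used by de Jong–Noot and Moonen for families of cyclic covers. The treatment of ramified points is in the spirit of Coleman [Co] and of the Katz–Lubin canonical subgroup.

## 2. The family and the choice of prime

From now on $N\ge5$ and $N\ne6$. Put $L=\mathbb Q(\zeta_N)$, and let $F$ be its real subfield.

The cohomology of $A_t$ is a sum of two-dimensional eigenspaces $H_a$, for $0<a<N$ prime to $N$. The Hodge line of $H_a$ is spanned by $\omega_a=x^{a-1}dx/y$. The involution $\iota(x,y)=(1/x,-y/x^N)$ satisfies $\iota^*\omega_a=\omega_{N-a}$. We use it to identify $H_a$ with $H_{N-a}$, and we index the eigenspaces by
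$$S=\{s=a/N:\ (a,N)=1,\ 0<s<\tfrac12\}.$$

Put $w=x^N$ and $f=w^2-2tw+1$. Then $N\omega_a=w^{s-1}f^{-1/2}dw$, so $\omega_a$ satisfies Legendre's equation
$$((1-t^2)y')'+s(s-1)y=0. \tag{1}$$
The cup product gives a horizontal alternating form $\{\xi,\xi'\}=\langle\iota^*\xi,\xi'\rangle$ on $H_a$. Each of the $2N$ Weierstrass points contributes the residue $1/(N^2(t^2-1))$ to $\{\omega_a,\nabla_t\omega_a\}$. Thus, for every $a$,
$$\{\omega_a,\nabla_t\omega_a\}=\frac{2}{N(t^2-1)}. \tag{2}$$
In particular the period map is not constant. The set of CM parameters is therefore countable. It is stable under $\operatorname{Aut}\mathbb C$, so it consists of algebraic numbers.

**Lemma 4.** *The following are equivalent: $A_t$ has CM; $A_t$ has a nonzero CM factor; $\operatorname{End}^0_L(A_t)\ne L$. In this case there is a nonzero $u\in\operatorname{End}^0_L(A_t)$ of trace zero over $L$ that commutes with $\iota$. It is unique up to $F^\times$, and $u^2\in F^\times$.*

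*Proof.* The algebra $\operatorname{End}^0_L(A_t)$ is a semisimple subalgebra of $M_2(L)$ preserving the Hodge lines. So it is $L$ or a quadratic étale $L$-algebra. In the second case $A_t$ has CM. Conversely, a Mumford–Tate torus has non-scalar commutant in $M_2(L)$. If the largest CM subvariety is nonzero and proper, its projector is a non-scalar $L$-linear endomorphism. This proves the equivalences.

The trace-zero elements form an $L$-line, on which conjugation by $\iota$ is a conjugate-linear involution. Take for $u$ a nonzero fixed vector. ∎

Put $\alpha=\frac12-s$. As $s$ runs through $S$, $\alpha$ runs through the reduced fractions in $(0,\frac12)$ with denominator $q$, where
$$q=2N\ \ (N\text{ odd}),\qquad q=N/2\ \ (N\equiv2\bmod4),\qquad q=N\ \ (4\mid N).$$
The map $N\mapsto q$ permutes the integers $\ge5$ other than $6$. We label an index by either $s$ or $\alpha$.

Let $p\nmid N$ be an odd prime.

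- The *digit* of $s$ is $k=\lfloor ps\rfloor$.
- The *successor* $\hat s\in S$ is the distance from $ps$ to the nearest integer.
- The *sign* of $s$ is $\epsilon=+$ if $\hat s=ps-k$, and $\epsilon=-$ otherwise.

The map $s\mapsto\hat s$ permutes $S$, and "orbit" refers to this permutation. We have
$$p\alpha=\tfrac{p-1}2-k+\epsilon\hat\alpha. \tag{3}$$

**Lemma 5.** *If $N\ne10,12,18$, there is an odd prime $p\nmid N$ with $p<q/2$ for which the digits $0$ and $1$ both occur.*

*Proof.* Since $q/2\le N$, the index $1/N$ will have digit $0$. For digit $1$ we need $a$ prime to $N$ in $(N/p,2N/p)$. If $a>N/2$, then $p=3$ and we use $N-a$.

If $N$ is odd, take $p\mid N-2$ and let $a$ be a power of $2$. If $N$ is even and $3\nmid N$, take $p=3$ and let $a$ be whichever of $N/2-1$ and $N/2-2$ is odd.

If $6\mid N$, let $p\ge5$ be the least prime not dividing $N$. Suppose $N>p^2$. Then $p<N/4\le q/2$, and Bertrand's postulate gives a prime $a\in(N/p,2N/p)$. We have $a>p$. If $a\mid N$, then $N/a<p$ would be divisible by every prime below $p$, which is impossible.

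If $N\le p^2$, Bonse's inequality gives $p\le7$, so $N=24$ or $30$. Take $p=a=5$ or $p=a=7$ respectively. ∎

Fix $p$ as in Lemma 5. For the three remaining values of $N$ use this table.

| $N$ | $q$ | $p$ | digits that occur | $p<q/2$ |
|---|---|---|---|---|
| 10 | 5 | 7 | 0, 2 | no |
| 12 | 12 | 5 | 0, 2 | yes |
| 18 | 9 | 7 | 0, 1, 2 | no |

## 3. Frobenius on a residue disc

Embed $\overline{\mathbb Q}$ in $\mathbb C_p$, with $v(p)=1$. Put $W=W(\overline{\mathbb F}_p)$ and $K=W[1/p]$. The only quadratic extension of $K$ is $K(\sqrt p)$. Extend the Frobenius $\sigma$ of $W$ to an isometric automorphism of $\mathbb C_p$. Let $\varphi$ act on power series by $\sigma$ on coefficients and by $T\mapsto T^p$. Put $R=W[[T]]$.

If $t\equiv\pm1$, then $C_t$ reduces to two rational curves meeting in $N$ nodes. So $A_t$ has toric reduction and cannot have CM. Every CM parameter therefore lies in a disc $v(T)>0$ of one of the following two kinds.

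**Finite discs.** Here $t=t_*+T$, with $t_*\in W$ and $1-t_*^2$ a unit. The curve is smooth over $R$. Put $\omega=\omega_a$.

**The disc at infinity.** Here $2t=T^{-N}$. The substitution $x=TX$ gives
$$y^2=1-X^N+T^{2N}X^{2N}.$$
The curve has a semistable model over $R$, obtained by normalizing over the conic $\xi\xi'=T^2$, where $\xi=T/x$ and $\xi'=Tx$. Its fibre at $T=0$ consists of two copies of $y^2=1-X^N$, exchanged by $\iota$ and meeting in at most two points.

The toric rank is at most $1$, which is less than $\phi(N)$. So $A_t$ extends to an abelian scheme over $R$. Put $\omega=T^{-a}\omega_a$. Since $a<N/2$, this form restricts to $X^{a-1}dX/y$ on one component and to $0$ on the other. It therefore generates the Hodge line over $R$.

In both cases let $M_s$ be the corresponding rank two summand of de Rham cohomology over $R$. Choose a basis $\omega,\eta$, with $\eta=\nabla_T\omega$ on finite discs. Since $p\nmid 2N$, the form $\{\,,\}$ is perfect. By (2),
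$$\{\omega,T\nabla_T\omega\}=T^m\cdot\text{unit},\qquad m=\begin{cases}1&\text{on finite discs},\\ 2N\alpha&\text{at infinity}.\end{cases} \tag{4}$$

Let $\Phi$ be the crystalline Frobenius. The map $V=p\Phi^{-1}:M_{\hat s}\to\varphi^*M_s$ is horizontal and multiplies $\{\,,\}$ by $p$. Its image is spanned by $\varphi^*\omega$ and $p\varphi^*\eta$. Writing $\hat\omega$ for the generator at $\hat s$, we have
$$V\hat\omega=h\,\varphi^*\omega+pg\,\varphi^*\eta,\qquad h,g\in R .$$

Modulo $p$, $h$ is given by the Cartier operator. The coefficient of $w^k$ in $f^{(p-1)/2}$ is congruent to the Legendre polynomial $P_k(t)$. Hence $h\equiv P_k(t)$ on finite discs, and $h\equiv T^{N(ps-\hat s)}P_k(t)$ at infinity.

Let $e$ be the order of $h\bmod p$ at $T=0$. Since $2k<p$, the leading coefficient of $P_k$ is a unit. So at infinity
$$e=0\ \text{ if }\epsilon=+,\qquad e=2N\hat\alpha\ \text{ if }\epsilon=-. \tag{5}$$

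A *solution* at $s$ is a horizontal linear map $\ell$ from $M_s$ to the analytic functions on the open disc. We identify it with $y=\ell(\omega)$. By Dwork's trick, evaluation at $T=0$ identifies the solutions with the dual of $(M_s/TM_s)\otimes\mathbb C_p$. Frobenius gives a semilinear bijection from solutions at $s$ to solutions at $\hat s$:
$$\mathcal Fy=h\,y^\varphi+pg\,\ell(\eta)^\varphi. \tag{6}$$

Now let $t_0$ be a CM parameter in the disc, with coordinate $T_0$. The endomorphism $u$ of Lemma 4 reduces to the closed fibre. It therefore acts on $(M_s/TM_s)[1/p]$ and commutes with Frobenius.

Parallel transport from $T=0$ to $T=T_0$ is the Berthelot–Ogus comparison isomorphism. It is compatible with endomorphisms, with no restriction on ramification [BO, §2]. Also, $u$ preserves the Hodge line at $T_0$. Calling the eigenvectors of $u$ among the solutions *eigensolutions*, we obtain:

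- **(E1)** At each $s$ there are exactly two lines of eigensolutions, and $\mathcal F$ maps them to the two lines at $\hat s$.
- **(E2)** The two lines are either both defined over $K$, or conjugate over $K(\sqrt p)$.
- **(E3)** At each $s$, some eigensolution vanishes at $T_0$.

For $y=\sum c_nT^n\ne0$ put $v_\nu(y)=\min_n(v(c_n)+n\nu)$. The *defect* of $y$ at a point $T_1$ of valuation $\nu$ is $v(y(T_1))-v_\nu(y)\ge0$. It is zero if a single monomial attains the minimum.

Let $\delta_s(T_1)$ be the larger of the defects of the two eigensolutions at $s$. If $T_0\neq0$, then $\delta_s(T_0)=\infty$ for all $s$. Put $\pi(T_1)=\sigma^{-1}(T_1^p)$.

**Lemma 6.** *If $\theta=1-(pm+e)\,v(T_1)>0$, then $\delta_s(\pi T_1)\ge\min(\delta_{\hat s}(T_1),\theta)$.*

*Proof.* Let $\nu=v(T_1)$. Since $e\nu<1$, we have $v(h(T_1))=v_\nu(h)=e\nu$. By (4), $T^m\ell(\eta)\in Ry+R\,Ty'$. Hence $v_\nu(\ell(\eta)^\varphi)\ge v_\nu(y^\varphi)-pm\nu$. By (6),
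$$v_\nu(\mathcal Fy-hy^\varphi)\ge v_\nu(hy^\varphi)+\theta .$$
Finally, $y^\varphi(T_1)=\sigma(y(\pi T_1))$ and $v_\nu(y^\varphi)=v_{p\nu}(y)$. ∎

## 4. Finite discs

Call $s$ *ordinary* if $P_k(t_*)$ is a unit. An index with digit $0$ is always ordinary.

We compute $\det V$ in the bases $\omega,\nabla_T\omega$ in two ways: by differentiating $V\hat\omega$, and from (2). This gives
$$hg'-h'g+T^{p-1}h^2\equiv(1-t^2)^{p-1}\pmod p. \tag{7}$$
Write $h=\sum h_nT^n$ and $g=\sum g_nT^n$. By (7), the matrix $U=\begin{pmatrix}h_0&g_0\\h_1&g_1\end{pmatrix}$ lies in $GL_2(W)$. So at a non-ordinary index, $e=1$ and $g_0$ is a unit.

On the initial values of a solution $y=\sum c_nT^n$, the map $\mathcal F$ acts by
$$\binom{c_0}{c_1}\longmapsto U\binom{\sigma c_0}{p\,\sigma c_1}. \tag{8}$$
By (1), $n!c_n\in Wc_0+Wc_1$. Therefore, for $n\ge2$,
$$v(c_n)\ge\min(v(c_0),v(c_1))-\tfrac{n-1}{p-1},\qquad v(nc_n)\ge\min(v(c_0),v(c_1))-\tfrac{n-2}{p-1}. \tag{9}$$

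### 4.1. Splitting the lattice

**Lemma 7.** *Suppose that an orbit contains an ordinary index, and that at each of its indices some eigensolution has $v(c_0)>v(c_1)$. Then at each of its indices the eigensolutions can be normalized as*
$$y_s:\ c_0\in pW,\ c_1=1;\qquad\qquad y_s^*:\ c_0=1,\ c_1\in W.$$
*If $s$ is ordinary, then $\mathcal Fy_s$ is proportional to $y_{\hat s}$.*

*Proof.* Let $u_s=\begin{pmatrix}a&b\\c&-a\end{pmatrix}$ be the matrix of $u$ on initial values, and let $v(u_s)$ be the least valuation of an entry. The hypothesis gives $v(b)>v(u_s)$. By (8),
$$u_{\hat s}=U\begin{pmatrix}\sigma a&\sigma b/p\\ p\,\sigma c&-\sigma a\end{pmatrix}U^{-1}.$$
So $v(u_{\hat s})\ge v(u_s)$. By periodicity $v(u_s)$ is constant on the orbit, and we scale it to be $0$.

Modulo $p$, $u_{\hat s}$ has the eigenvectors $(0,1)$ and $(h_0,h_1)$. If $s$ is ordinary they are independent. A nonzero diagonalizable matrix of trace zero is invertible, so $\det u_{\hat s}$ is a unit. The determinant is then a unit throughout the orbit. Hence $W^2$ is the direct sum of the eigenlines at each index, which gives the normalization.

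At an ordinary index, (8) shows that $\mathcal Fy_s^*$ is proportional to $y^*_{\hat s}$. The last assertion follows from (E1). ∎

### 4.2. CM parameters are unramified

**Proposition 8.** *Every CM parameter in a finite disc lies in $W$.*

*Proof.* Suppose $t_0\notin W$. Choose $t_*\in W$ as close as possible to $t_0$, so that $v(T_0)\notin\mathbb Z$. Let $j\ge0$ be least with $\nu:=p^jv(T_0)\ge1/(p+1)$, and put $T_1=\pi^jT_0$. Then $\nu\notin\mathbb Z$. By Lemma 6, for every $s$,
$$\delta_s(T_1)>0,\qquad\text{and}\qquad\delta_s(T_1)\ge1-\nu\ \text{ if all indices are ordinary}. \tag{10}$$

*Step 1: at every index some eigensolution has $v(c_0)>v(c_1)$.*

If $\nu>1/(p-1)$, then (9) shows that a solution of positive defect satisfies
$$v(c_0)-v(c_1)=\nu. \tag{11}$$

Suppose instead that $\nu\le1/(p-1)$. Put $\rho=p\nu-1/(p-1)$, so that $0<\rho\le1$. If $c_0=1$ and $v(c_1)\ge0$, then (6) and (9) show that $T^e$ is the single dominant monomial of $\mathcal Fy$. So an eigensolution $y$ for which $\mathcal Fy$ has positive defect satisfies $v(c_0)>v(c_1)$.

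Lemma 7 therefore applies to every orbit containing an ordinary index. The eigensolutions there are defined over $K$, so (11) is impossible. Hence $\nu\le1/(p-1)$.

*Step 2: $\nu=1/(p-1)$.*

Write $O(r)$ for a series with $v_\nu\ge r$. Take an eigensolution $y$ such that $\mathcal Fy$ has positive defect. Normalize $c_1=1$ and put $c=\sigma c_0$. By (6) and (9),
$$\mathcal Fy=h\,\bigl(c+T^p+O(p\nu+\rho)\bigr)+pg\,\bigl(1+O(p\nu)\bigr). \tag{12}$$

Let $s$ be ordinary, so that $y=y_s$. By (8), both initial values of $\mathcal Fy_s$ are divisible by $p$. Since $\mathcal Fy_s$ is proportional to $y_{\hat s}$, its constant term is divisible by $p^2$. With $\gamma_s=g/h-g_0/h_0$, we get
$$\mathcal Fy_s/h=p\gamma_s(T)+T^p+O(\min(2,p\nu+\rho)). \tag{13}$$
By (7),
$$\gamma_s'\equiv(1-t^2)^{p-1}P_k(t)^{-2}-T^{p-1}\pmod p. \tag{14}$$
So $\gamma_s'(0)$ is a unit. Positive defect in (13) now forces $1+\nu=p\nu$. Thus $\nu=1/(p-1)$ and $\rho=1$.

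*Step 3: all indices are ordinary.*

At a non-ordinary index, the only possible dominant monomials in (12) are $h_1cT$ and $pg_0$. Positive defect forces $\nu+v(c)=1$. By (E2), this requires $p=3$ and $v(c)=\frac12$.

For $p=3$ the digits are $0$ and $1$, and digit $1$ gives $\hat\alpha=3\alpha$. So every orbit contains the digit $0$. Lemma 7 then gives $c\in pW$, a contradiction.

*Step 4: comparing two indices.*

By (10) and (13), $v(p\gamma_s(T_1)+T_1^p)\ge2$ for every $s$. So for any two indices $r,s$,
$$v(\gamma_s(T_1)-\gamma_r(T_1))\ge1=(p-1)\nu .$$
It follows that $\gamma_s\equiv\gamma_r\pmod{(p,T^{p-1})}$. Take $r$ with digit $0$ and differentiate. By (14),
$$P_k(t)^2\equiv1\pmod{(p,T^{p-2})}$$
for every digit $k$ that occurs.

This is false for $k=1$, since $t^2-1$ is a unit. It is false for $k=2$ and $p\ge5$, since $P_2^2-1=\frac34(t^2-1)(3t^2+1)$ has simple roots modulo $p$. By our choice of $p$, one of these two cases occurs. ∎

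### 4.3. The obstruction modulo $p^2$

**Proposition 9.** *A finite disc contains at most one CM parameter $t_0$. If $t_0\ne0$, then $N\in\{10,12\}$ and $3t_0^2\equiv1\pmod p$.*

*Proof.* By Proposition 8 we may take $t_*=t_0$. By (E3), Lemma 7 applies, with $y_s(0)=0$. So $g_0=0$ at every ordinary index. In other words, at such an index $\Phi$ maps the Hodge line of $C_{t_0}$ into the Hodge line.

*Uniqueness.* Suppose that a second CM parameter has coordinate $T_2\in pW$, and put $n=v(T_2)$. Apply (E3) and Lemma 7 to its endomorphism. By (9), the resulting $y_s$ have $v(c_0/c_1)=n$ throughout an orbit containing the digit $0$. At the index with digit $0$ we have $g_0=0$. So by (8), $\mathcal F$ lowers $v(c_0/c_1)$ by at least $1$. This is a contradiction.

*The obstruction.* We compute the image of $\Phi(\omega_a)/p$ in $H^1(C_{t_0}\bmod p,\mathcal O)$. It is represented by the Deligne–Illusie cocycle [DI]: the difference of two local lifts of Frobenius, divided by $p$ and applied to $\omega_a$.

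Away from the Weierstrass points use the lift $x\mapsto x^p$. At a Weierstrass point above a root $\beta$ of $f$, raise the local parameter $\sqrt{w-\beta}$ to the $p$-th power. On $w$ the two lifts differ by $pD_\beta(w)$, where
$$D_\beta=\frac{w^p-\sigma\beta-(w-\beta)^p}{p},\qquad D_\beta'=w^{p-1}-(w-\beta)^{p-1}.$$
Since $\omega_a=x^a\,dw/(Nwy)$, the cocycle is $\pm D_\beta\,(x^a/(Nwy))^p$.

Write $pa=kN+a'$. The Serre pairing of the cocycle with $\omega_{N-a'}$ is $\pm(2/N)G_k$, where
$$G_k=\sum_\beta\operatorname{Res}_{w=\beta}\ D_\beta\,w^{k-p}f^{-(p+1)/2}\,dw\ \in\overline{\mathbb F}_p .$$
So $G_k=0$ whenever $k$ is the digit of an ordinary index. In particular $G_0=0$.

Put $r=(p-1)/2$. In characteristic $p$,
$$d(f^{-r})=(w-t_0)f^{-r-1}dw,\qquad d(wf^{-r})=(2w^2-3t_0w+1)f^{-r-1}dw .$$
The function $(w-\beta)^{p-1}f^{-r}$ is regular at $\beta$. Integration by parts and the residue theorem therefore give
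$$G_1-t_0G_0=-\sum_\beta\operatorname{Res}_\beta f^{-r}\frac{dw}w=1,$$
$$2G_2-3t_0G_1+G_0=-\sum_\beta\operatorname{Res}_\beta f^{-r}dw=0 .$$
Hence $G_1=1$ and $G_2=3t_0/2$.

If the digit $1$ occurs, it cannot be ordinary, so $t_0\equiv0$. If $N=10$ or $12$, the digit $2$ occurs, so $t_0\equiv0$ or $P_2(t_0)\equiv0$. Finally, $0$ is a CM parameter, so by uniqueness $t_0\equiv0$ forces $t_0=0$. ∎

## 5. The disc at infinity

**Proposition 10.** *The disc at infinity contains no CM parameter.*

*Proof.* Put $z=T^{2N}=1/(4t^2)$ and $z^\alpha=T^{2N\alpha}$.

*Two distinguished solutions.* The group $\mu_N$ acts on $T$. Its induced action on $M_s$ commutes with $\nabla$ and $V$. It splits $M_s/TM_s$ into the line spanned by $\omega$ and a complementary line, with distinct, mutually inverse characters.

Let $A,B$ be the solutions dual to generators of these two lines. By (1), up to units of $W$,
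$$A=f_-(z),\qquad B=\alpha^{-1}z^\alpha f_+(z),\qquad f_\pm=\sum_{n\ge0}\frac{(\frac12\pm\alpha)_{2n}}{n!\,(1\pm\alpha)_n}z^n .$$
The factor $\alpha^{-1}$ is forced by the Wronskian (4).

The map $V$ respects these splittings. By the description of its image and by (5), up to units,
$$(\mathcal FA,\mathcal FB)=(\hat A,\,p\hat B)\ \text{ if }\epsilon=+,\qquad (\mathcal FA,\mathcal FB)=(\hat B,\,p\hat A)\ \text{ if }\epsilon=-.$$
Define the *position* of $c_0A+c_1B$ to be $v(c_0/c_1)$, allowing $\pm\infty$. Then $\mathcal F$ changes positions by
$$x\mapsto x-1\quad(\epsilon=+),\qquad x\mapsto1-x\quad(\epsilon=-). \tag{15}$$
By (E2), the finite positions of eigensolutions lie in $\frac12\mathbb Z$. If one of the two positions lies in $\frac12+\mathbb Z$, the two are equal.

*Regular indices.* Suppose there is a CM parameter in the disc. For a point with $v(z)=\mu$, the quantity $(pm+e)v(T)$ in Lemma 6 is $p\alpha\mu$ or $(p\alpha+\hat\alpha)\mu$, according to the sign. By (3) it is less than $p\mu/2$. Applying Lemma 6 repeatedly, we obtain a point $T_1$ with
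$$\mu=v(z(T_1))>2/p,\qquad \delta_s(T_1)>0\ \text{ for all }s.$$

Call $\alpha$ *regular* for $\mu$ if $v(1\pm\alpha/j)<j\mu$ for all $j\ge1$. We have $(\frac12\pm\alpha)_{2n}/n!^2\in\mathbb Z_p$ and
$$\frac{n!}{(1\pm\alpha)_n}=\sum_{j=1}^n(-1)^{j-1}\binom nj\frac1{1\pm\alpha/j}.$$
So for regular $\alpha$, the constant term is the single dominant term of $f_\pm$. Positive defect then implies:
$$\text{some eigensolution has position }x_\alpha:=\alpha\mu-v(\alpha);\quad\text{in particular }\alpha\mu\in\tfrac12\mathbb Z. \tag{16}$$

*Step 1: $\mu\in\frac q2\mathbb Z$.*

Suppose first that $p<q/2$. Define $n\ge1$ by $p^n<q/2<p^{n+1}$, and put $\Lambda=\lfloor\log_p(q+1)\rfloor$. Then $1\le\Lambda\le n+1$.

Since $qj+1<jp^{\Lambda+1}\le p^{j\Lambda+1}$, we have $v(qj\pm1)\le j\Lambda$. Also, $1\pm p^i/(qj)$ is a unit unless $p^i\mid j$. Hence, for $0\le i\le n$, the index $\alpha=p^i/q$ is regular whenever $p^i\mu>\Lambda$.

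Now $p^n\mu>2p^{n-1}\ge n+1\ge\Lambda$, so (16) gives $p^n\mu\in\frac q2\mathbb Z$. We descend on the exponent. If $p^i\mu\in\frac q2\mathbb Z$ with $i\ge1$, then $p^{i-1}\mu\ge q/(2p)$. If moreover $p^{i-1}\mu>\Lambda$, then (16) gives $p^{i-1}\mu\in\frac q2\mathbb Z$.

Since $q>2p$ and $q\ge p^\Lambda-1$, the descent can fail only when
$$p=3,\qquad q\in\{8,10,11\},\qquad \mu=q/6 .$$
In these cases $x_{3/q}=-\frac12$, so both positions at $\alpha=3/q$ equal $-\frac12$. The signs around the orbit of $3/q$ are respectively
$$(+,+),\qquad(-,+),\qquad(-,-,+,+,+).$$
By (15), one circuit acts on positions by $x\mapsto x-2$, $x\mapsto -x$, or $x\mapsto x-3$. None of these fixes $-\frac12$, contradicting (E1). So the descent succeeds.

It remains to treat $p=7$ with $q\in\{5,9\}$. Here $v(qj\pm1)\le j/3$: this is checked directly for $j=1,2$, and $9j+1<7^{\lfloor j/3\rfloor+1}$ for $j\ge3$. So $\alpha=1/q$ is regular for every value greater than $\frac13$.

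If $\mu\le\frac13$, Lemma 6 still applies at $\alpha=1/q$. Then (16) at $\pi T_1$ gives $7\mu\ge q/2\ge\frac52$, which is false. So $\mu>\frac13$, and (16) at $\alpha=1/q$ completes Step 1.

*Step 2: the contradiction.*

Put $b=\mu/q\in\frac12\mathbb Z_{>0}$. Every $\alpha=r/q$ is now regular, because
$$v(qj\pm r)\le\log_3(3qj/2)<qj/2 .$$
So (16) holds at every index, with $x_\alpha=rb-v(r)\ge\frac12$.

We claim that $x_\alpha$ is the larger of the two positions. Every orbit contains a sign $-$. Otherwise (15) would translate a finite position around the orbit, contradicting (E1).

Immediately after a sign $-$, the smaller position is at most $\frac12$, and signs $+$ preserve this bound. So the smaller position is at most $\frac12$ everywhere. If it equals $x_\alpha$, it equals $\frac12$, and then the two positions coincide. This proves the claim.

Consequently $x_{\hat\alpha}=x_\alpha-1$ at every index of sign $+$. In each case there is an index where this fails:

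- If $p<q/2$, then $1/q\mapsto p/q$ has sign $+$, giving $pb-1=b-1$.
- If $(q,p)=(5,7)$, then $1/5\mapsto2/5$ has sign $+$, giving $2b=b-1$.
- If $(q,p)=(9,7)$, then $4/9\mapsto1/9$ has sign $+$, giving $b=4b-1$.

None of these equations has a solution in $\frac12\mathbb Z_{>0}$. ∎

## 6. Proof of Theorem 1

The curve $C_0$ is a quotient of a Fermat curve, so $A_0$ has CM. Propositions 9 and 10 now prove the theorem for $N\ne10,12$.

For $N=10$ or $12$, they show that there are at most two nonzero CM parameters. The set of these is stable under Galois conjugation. It is also stable under $t\mapsto-t$, by the substitution $x\mapsto\zeta_{2N}x$. So it is either empty or of the form $\{\pm t_0\}$ with $t_0^2\in\mathbb Q$.

**The case $N=10$.** The functions $X=x^2+x^{-2}$ and $Y=y/x^5$ map $C_t$ to
$$D_t:\quad Y^2=X^5-5X^3+5X-2t.$$
The forms $dX/Y$ and $X\,dX/Y$ pull back to $2(\omega_7-\omega_3)$ and $2(\omega_9-\omega_1)$. Hence $A_t$ is isogenous to $(\operatorname{Jac}D_t)^2$.

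Van Wamelen [vW] proved that the Jacobian of
$$y^2=4x^5-30x^3+45x-22$$
has CM by the cyclic quartic field $E=\mathbb Q\bigl(\sqrt{-5-\sqrt5}\bigr)$; see also [BS]. The substitution $x=\sqrt{3/2}\,X$ identifies this curve over $\mathbb C$ with $D_t$ for $t^2=242/243$. These are therefore the two nonzero CM parameters.

**The case $N=12$.** Suppose that $t_0\ne0$ is a CM parameter, and take $t_*=t_0$. Here $p=5$, and $1/12$ and $5/12$ form one orbit. Let $\lambda_1,\lambda_5$ be the eigenvalues of $u$ on $\omega_1,\omega_5$. They lie in $K$ by Lemma 7.

The index $1/12$ is ordinary. So $\Phi\omega_1$ is proportional to $\omega_5$, and $\sigma\lambda_1=\lambda_5$.

The index $5/12$ is not ordinary, since $3t_0^2\equiv1$. There $g_0\ne0$, so $\Phi\omega_5$ is not proportional to $\omega_1$. It lies in the other eigenline, and $\sigma\lambda_5=-\lambda_1$. Thus $\sigma^2\lambda_1=-\lambda_1$.

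The curve has the model $y^2=x^{24}-2t_0^2x^{12}+t_0^2$ over $\mathbb Q$, on which the line spanned by $\omega_1$ is rational. The group generated by $\mu_{12}$, $\iota$ and the hyperelliptic involution is Galois stable. By the uniqueness in Lemma 4, every Galois conjugate of $u$ lies in $Fu$.

So every conjugate of $\lambda_1$ lies in $\mathbb Q(\sqrt3)\lambda_1$, and $\lambda_1^2\in\mathbb Q(\sqrt3)$. The field $\mathbb Q(\sqrt3,\lambda_1)$ is therefore Galois of degree at most $4$. Since $\sigma$ acts on it with order $4$, it is cyclic quartic.

But $\mathbb Q(\sqrt3)$ lies in no cyclic quartic field, because $3$ is not a sum of two rational squares. This contradiction completes the proof. ∎

## 7. Proofs of Theorems 2 and 3

We use two standard consequences of Wüstholz's analytic subgroup theorem [SW]. In both, the varieties and the holomorphic differentials are defined over $\overline{\mathbb Q}$.

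- **(W1)** If the periods of a nonzero holomorphic differential on a simple abelian variety span a one-dimensional $\overline{\mathbb Q}$-space, then the variety has CM.
- **(W2)** If two abelian varieties have no common isogeny factor, then the $\overline{\mathbb Q}$-spans of their holomorphic periods meet only in $0$.

**Proof of Theorem 2.** Write $s=\frac12-\frac1q=a/N$ in lowest terms. Then $N=10$ exactly when $q=5$.

(a) In the variable $J=1/(1-t^2)$, equation (1) has exponent differences $1/q,\ 1/2,\ 0$ at $J=0,1,\infty$. So the inverse function $\tau$ of $J_q$ is a Möbius transform of the ratio of the periods of $\omega_a$ over an $L$-basis of $H_1(A_t,\mathbb Q)$. This transformation matches the parabolic fixed points, which are algebraic on both sides. It therefore has algebraic coefficients.

Let $t$ be algebraic. If $\tau$ is algebraic, then (W1) and Lemma 4 show that $A_t$ has CM. Conversely, if $A_t$ has CM, the Hodge line is an eigenline of $u\in M_2(L)$, so $\tau$ is algebraic. By Theorem 1 this happens exactly when $J=1$, or $q=5$ and $J=243$. The remaining value $J=0$ gives elliptic points, which are algebraic.

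(b) The curve $y^2=x^{4q}-2tx^{2q}+1$ covers $C_t$. By $X=x^2+x^{-2}$ and $Y=y/x^q$, it also covers $Y^2=2T_q(X/2)-2t$. The form $dX/Y$ pulls back to $2(x^{q+1}-x^{q-3})dx/y$, which is a combination of the pullbacks of $\omega_a$ and $\omega_{N-a}$.

So the Jacobian in (b) shares a factor with $A_t$. Lemma 4 and Theorem 1 give necessity. Sufficiency follows from the Fermat quotient at $t=0$ and from §6.

(c) Let $z=t^2$. The function in question is the solution $y(t)$ of (1) with $y(0)=1$ and $y'(0)=0$.

At $t=0$, the automorphism $x\mapsto\zeta_{2N}x$ has the eigenvectors $\omega_a$ and $\nabla_t\omega_a$, with distinct eigenvalues. So $\nabla_t\omega_a$ has type $(0,1)$ there, and some $\gamma\in H_1(A_0,\overline{\mathbb Q})$ kills it without killing $\omega_a$. Transporting $\gamma$, we get
$$\int_\gamma\omega_a(t)=y(t)\int_\gamma\omega_a(0).$$
The left side is nonzero, because the flat Hermitian form has opposite signs on types $(1,0)$ and $(0,1)$.

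If $t\neq0$ and $y(t)$ are both algebraic, (W2) shows that $A_t$ and $A_0$ share a factor. By Lemma 4 and Theorem 1, $N=10$ and $t^2=242/243$. The common simple factor has CM by $E$, while $A_0$ has CM by $\mathbb Q(\zeta_{20})$. Hence $E\subset\mathbb Q(\zeta_{20})$. However,
$$2(\zeta_5-\zeta_5^{-1})^2=-5-\sqrt5, \tag{17}$$
and $\sqrt2\notin\mathbb Q(\zeta_{20})$. This is a contradiction. ∎

**Proof of Theorem 3.** The curve $y^2=x^{2N}+cx^N+d$ is a model over $\mathbb Q$ of $C_t$, with $t^2=c^2/(4d)$. A primitive eigenspace of its $\ell$-adic cohomology is a two-dimensional representation of $\operatorname{Gal}(\overline{\mathbb Q}/L)$. Counting points shows that the Frobenius traces at good primes above $p\equiv1\pmod N$ are the numbers $-\lambda_\chi$, with $\chi$ of order $N$. These numbers are Galois conjugate, so they vanish together.

Outside the exceptional case, Theorem 1 and Lemma 4 give $\operatorname{End}^0_L(A_t)=L$. By Faltings's theorems [Fa], the representation is absolutely irreducible on every open subgroup. The Zariski closure of its image therefore contains $SL_2$, and the trace vanishes identically on none of its components. Serre's $\ell$-adic Chebotarev theorem [Se] shows that the primes of trace zero have density zero.

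In the exceptional case, $\operatorname{End}^0(A_t)=M_2(E)$ by §6. So $\operatorname{End}^0_L(A_t)$ is the compositum $LE$, which equals $L(\sqrt2)$ by (17). Choose $u$ in it with $u^2=2$.

The eigenvalue of $u$ on the rational differential $dx/y$ is $\pm\sqrt2$. Hence $\operatorname{Gal}(\overline{\mathbb Q}/L)$ acts on $u$ through the character of $L(\sqrt2)/L$. For $p\equiv11,21\pmod{40}$ with $p\nmid d$, the reduction is good and Frobenius anticommutes with $u$. Its trace is therefore zero.

Finally, the pair $(44,486)$ satisfies $243c^2=968d$. For these primes and $\chi$ of order $10$, the nonzero vector $\chi-\bar\chi$ lies in the kernel of the matrix indexed by $\mathbb F_p^\times$. It vanishes at $\pm1$, so it also gives a kernel vector of the truncated matrix. ∎
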